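# Quasi-isometric rigidity of solvable groups of finite rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finitely generated group quasi-isometric to a solvable group of finite rank is, modulo a locally finite normal subgroup, virtually solvable of finite rank. The locally finite subgroup cannot be omitted. It follows that the class of virtually solvable groups of type $FP_\infty$ is closed under quasi-isometry. We also obtain a new proof of the Eskin–Fisher–Whyte conjecture on polycyclic groups. The main tool is Kolmogorov complexity, viewed as a Lipschitz function on an asymptotic cone.

## 1. Introduction

Dymarz [D2] described the cocompact envelopes of several solvable groups, using the fact that their quasi-isometries respect a height function. Behind that work is a question of Farb and Mosher [FM3, Questions 2 and 4]: which classes of solvable groups are quasi-isometrically rigid? The class of all solvable groups is not [Er].

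A group has *finite rank* if, for some $r$, each finitely generated subgroup can be generated by $r$ elements. Solvable groups of finite rank include the polycyclic groups, the groups $BS(1,n)$, and all finitely generated solvable subgroups of $GL_n(\overline{\mathbb Q})$. The best previous results are the following.

* Rigidity holds for nilpotent groups (Gromov [Gr]), for non-polycyclic finitely presented abelian-by-cyclic groups (Farb–Mosher [FM1, FM2]), and for some higher rank analogues of $BS(1,n)$ (Taback–Whyte [TaW]).
* Eskin, Fisher and Whyte [EFW] treated Sol. Further solvable Lie groups were treated in [Pe, D1, DFX]. A September 2026 preprint of OpenAI [OAI] proves the Eskin–Fisher–Whyte conjecture that the class of virtually polycyclic groups is rigid.
* Let $\Gamma$ be a general solvable group of finite rank. Shalom [Sh] proved that a group $\Lambda$ quasi-isometric to $\Gamma$ has finite rank if $\Lambda$ is assumed solvable and torsion-free. Le Boudec [LB] proved that $\Lambda$ is virtually solvable of finite rank if it shares a cocompact envelope with $\Gamma$ and has no infinite locally finite normal subgroup. Sharing an envelope is a stronger hypothesis than being quasi-isometric.
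* Le Boudec also showed that $\mathbb Z^2\times(F\wr\mathbb Z)$, with $F$ any nontrivial finite group, is quasi-isometric to a solvable group of finite rank.

We show that a locally finite normal subgroup, as in the last example, is the only obstruction to rigidity.

**Theorem A.** *Let $\Gamma$ be a finitely generated virtually solvable group of finite rank, and let $\Lambda$ be any finitely generated group quasi-isometric to $\Gamma$. Then $\Lambda$ has a locally finite normal subgroup $T$ such that $\Lambda/T$ is virtually a torsion-free solvable group of finite rank, with the same Hirsch length as $\Gamma$.*

**Corollary B.**

1. *If, in Theorem A, $\Lambda$ has no infinite locally finite normal subgroup, then $\Lambda$ is virtually solvable of finite rank.*
2. *A finitely generated group quasi-isometric to a solvable group of type $FP_\infty$ is virtually solvable of type $FP_\infty$.*
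3. *(First proved in [OAI].) A finitely generated group quasi-isometric to a polycyclic group is virtually polycyclic.*

Farb and Mosher ask whether the class of finitely presented solvable groups is rigid. Part 2 answers this for groups of type $FP_\infty$. We do not settle the general finitely presented case.

Theorem A follows from Theorem C below, a height rigidity theorem for solvable groups built from real and $p$-adic pieces. For the connected Lie groups considered there, [OAI] proves height rigidity with bounded error. Our error term is weaker, but it suffices.

**Method.** Relative to an oracle that knows a quasi-isometry $f$, rescaled Kolmogorov complexity is an $f$-invariant Lipschitz function on the asymptotic cone. Its paths of local maxima detect the volumes of certain boxes. This forces $f$ to act affinely on heights along generic flats (§5). A second complexity argument continues these affine maps across the faces of a box (§6). Averaging then removes the genericity (§7).

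**Credit.** Boxes go back to [EFW]. For connected Lie groups, [OAI] already uses the volume function $W$, its finite symmetry group, a polynomial image estimate, and the final deduction by an invariant mean and Gromov's theorem. We use no result of [OAI], and no coarse differentiation, ergodic theory or reduced cohomology. Lemma 3.6 uses the method of refinements of Christ and Tao–Wright [Ch, TW]. Rescaled complexity is analogous to Hrushovski's coarse pseudofinite dimension [Hr].

## 2. Models and the height theorem

Put $\mathbb Q_\infty=\mathbb R$. A *model* is a compactly generated unimodular locally compact group $G=NP$ with the following properties.

* $N$ is an open normal subgroup and $G/N$ is abelian.
* $N$ is an open subgroup of $\exp\mathfrak n$, where $\mathfrak n=\bigoplus_v\mathfrak n_v$ is a sum over finitely many places of $\mathbb Q$, and $\mathfrak n_v$ is a finite-dimensional nilpotent Lie algebra over $\mathbb Q_v$.
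* $P$ is a finitely generated nilpotent subgroup.

**Proposition 2.1.** *Every finitely generated virtually solvable group $\Gamma$ of finite rank is quasi-isometric to a model.*

*Proof.* The group $\Gamma$ is minimax [LR]. By [KL, Theorem 1.5 and Proposition 1.3], $\Gamma=\Gamma^*/Z$, where $\Gamma^*$ is finitely generated, virtually torsion-free and virtually solvable minimax. Moreover $Z$ lies in a nilpotent normal subgroup $M$ with virtually abelian quotient. Pass to finite index so that $\Gamma^*$ is torsion-free, $\Gamma^*/M$ is abelian, and $\Gamma^*=MP$ with $P$ finitely generated nilpotent. The last reduction is the theorem on nilpotent near supplements [LR, Chapter 10].

We use a standard construction (compare [CT]). For $H\le M$, let $\widetilde H$ be the product of the real Mal'cev completion of $H$ and the closure of $H$ in $\prod_pM(\mathbb Q_p)$. Here $p$ runs over the finitely many primes for which $M$ has a quasicyclic $p$-section. Then $H$ is a cocompact lattice in $\widetilde H$. Hence $\Gamma^*$ is a cocompact lattice in
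$$G^*=(\widetilde M\rtimes\Gamma^*)/\{(m^{-1},m):m\in M\}=\widetilde MP,$$
and $\Gamma$ maps with finite kernel onto a cocompact lattice in $G^*/\widetilde Z$.

Let $Z'$ be generated by the real and $p$-adic one-parameter subgroups of $\widetilde Z$. It is normal in $G^*$ and is the exponential of an ideal. A noncompact closed subgroup of a $p$-adic unipotent group contains a one-parameter subgroup, so $\widetilde Z/Z'$ is compact. Thus $G^*/Z'$ is a model quasi-isometric to $\Gamma$. ∎

Fix a model $G$. Constants $C$ depend only on $G$ unless stated otherwise.

Since $P$ is nilpotent and $[P,P]\subset N$ acts unipotently, each $\mathfrak n_v$ splits over $\overline{\mathbb Q}_v$ into generalized eigenspaces of $P$. Grouping these by absolute value gives a Lie algebra grading $\mathfrak n=\bigoplus_\alpha\mathfrak n_\alpha$, in which the eigenvalues of $p\in P$ on $\mathfrak n_\alpha$ have absolute value $e^{\alpha(p)}$.

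The *weights* $\alpha$ extend to homomorphisms $G/N\to\mathbb R$. Let $V$ be the dual of their span, and let $h:G\to V$ be the resulting homomorphism, the *height*. Viewing weights as linear forms on $V$, we have
$$\|\mathrm{Ad}\,p|_{\mathfrak n_\alpha}\|\le C(1+|p|_P)^Ce^{\alpha(h(p))}.\tag{1}$$
By unimodularity, the weights, counted with multiplicity, sum to zero.

Let $\mathfrak u$ be the subalgebra generated by the $\mathfrak n_\alpha$ with $\alpha\neq0$. It is an ideal. Each such $\exp\mathfrak n_\alpha$ is contracted by an element of $P$, so $U=\exp\mathfrak u$ lies in $N$. With $N_0=N\cap\exp\mathfrak n_0$ we have $G=UN_0P$.

The nilpotent group $P$ acts unipotently on $P\cap N$, so $P\cap N\subset N_0$. Subgroups of $P$ are at most polynomially distorted, so $\|\log p\|\le C(1+|p|_P)^C$ for $p\in P\cap N$.

Choose generators $e_1,\dots,e_r$ of $\mathfrak u$, each lying in some $\mathfrak n_v\cap\mathfrak n_{\alpha_j}$, that project to a basis of $\mathfrak u/[\mathfrak u,\mathfrak u]$. All the $\alpha_j$ are nonzero. Let $\ell_1,\dots,\ell_\nu$ represent the distinct rays $\mathbb R_{>0}\alpha_j$. Every weight of $\mathfrak u$ is a sum of $\alpha_j$'s. Hence the $\ell_i$ span $V^*$ and
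$$\textstyle\sum_i\beta_i\ell_i=0\quad\text{with all }\beta_i>0.\tag{2}$$

Give $G$ a word metric. A *chain* of length $m$ is a sequence $x_0,\dots,x_m$ with consecutive distances at most $1$. Its *height variation* is $\max_k|h(x_k)-h(x_0)|$.

**Theorem C.** *Let $G$ be a model. There is a finite group $\mathcal A\le GL(V)$, and for each quasi-isometry $f:G\to G$ an element $A_f\in\mathcal A$, with the following property. If $f$ is an $(L,L)$-quasi-isometry, $\varepsilon>0$, and $x,y$ are joined by a chain of length $m$ and height variation $H$, then*
$$\big|hf(y)-hf(x)-A_f(h(y)-h(x))\big|\le\varepsilon H+C_{L,\varepsilon}\log(m+2).$$

In proving this we may assume $V\ne0$.

We record the shape of a chain. Write each step as $x_{k-1}^{-1}x_k=u_k\pi_k$. Here $u_k$ lies in a fixed compact subset of $U$, and $\pi_k$ lies in the product of a fixed compact subset of $N_0$ and a fixed finite subset of $P$. With $\varpi_k=\pi_1\cdots\pi_k$,
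$$x_0^{-1}x_m=\Big(\prod_k\varpi_{k-1}u_k\varpi_{k-1}^{-1}\Big)\varpi_m.\tag{3}$$
By (1), $\varpi_k=n_kp_k$ with $n_k\in N_0$, $\|\log n_k\|\le Cm^C$ and $|p_k|_P\le Cm$. The weight $\alpha$ component of the logarithm of the $k$th factor in (3) has norm at most $Cm^Ce^{\alpha(h(x_{k-1})-h(x_0))}$.

By the Baker–Campbell–Hausdorff formula, the logarithm of a product of $m$ exponentials is a sum of at most $Cm^C$ brackets, with coefficients in a fixed finite set. So a chain of height variation at most $H$ has $x_0^{-1}x_m=pn$, where $|p|_P\le Cm$, $n\in N$ and $\|\log n\|\le Cm^Ce^{CH}$. Comparing volumes gives the following bound.

**Lemma 2.2.** *The endpoints of chains from $1$ of length at most $m$ and height variation at most $H$ are covered by $C(m+1)^Ce^{CH}$ unit balls.*

## 3. Boxes

Fix a nonprincipal ultrafilter $\omega$ and real numbers $R=(R_n)$ tending to infinity. We work in the ultrapowers ${}^*G$, ${}^*\mathfrak u$, and so on, and suppress the index $n$. The *exponent* of a positive number $t=(t_n)$ is $\lim_\omega R_n^{-1}\log t_n$. We call $t$ *subexponential* if its exponent is at most $0$.

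An *internal* set is an ultraproduct of Borel sets. We use countable saturation: an internal set covered by countably many internal sets is covered by finitely many of them.

Haar measure on $U$ corresponds to Haar measure on $\mathfrak u$. For a subset $Z$ of ${}^*U$ or ${}^*\mathfrak u$, let $\delta(Z)$ be the supremum of the exponents of the volumes of its internal subsets. By inner regularity, these subsets can be taken to be ultraproducts of compact sets.

**Until the end of Proposition 7.2, $h$ and $d$ denote the rescaled limits $\lim_\omega h/R$ and $\lim_\omega d/R$.** The asymptotic cone is the pseudometric space $X=\{x\in{}^*G:|x|=O(R)\}$. We also need the group
$$\Pi=\{np:\ n\in{}^*N_0,\ p\in{}^*P,\ \|\log n\|\text{ and }|p|_P\text{ subexponential},\ h(p)\text{ finite}\}.$$

### The volume function

Let $\mathcal O_v\subset{}^*\mathbb Q_v$ be the valuation ring of elements of subexponential absolute value, and put $\mathcal O=\prod_v\mathcal O_v$. An *$\mathcal O$-lattice* is a finitely generated $\mathcal O$-submodule that spans ${}^*\mathfrak u$. Linear algebra over valuation rings gives the following facts.

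* At each place, a basis of maximal determinant chosen among the generators is an $\mathcal O_v$-basis. The value of $\delta$ is the sum of the exponents of these determinants.
* The intersection of two $\mathcal O$-lattices is an $\mathcal O$-lattice.
* On $\mathcal O$-lattices, $\delta$ is strictly increasing under inclusion and additive in short exact sequences.

For a nonempty compact set $K\subset V$, put $b_i(K)=\max_K\ell_i$ and $b(K)=(b_i(K))_i$. Let $\xi_j(K)=\lambda_je_j$, where $|\lambda_j|$ has exponent $\max_K\alpha_j$. Let $\mathfrak L_K$ be the Lie $\mathcal O$-algebra generated by the $\xi_j(K)$. It is an $\mathcal O$-lattice that depends only on $b(K)$. Define
$$U_K=\exp\mathfrak L_K,\qquad U_\infty=\bigcup_KU_K,\qquad W(K)=\delta(U_K),\qquad I(K,K')=\delta(U_K\cap U_{K'}).$$

**Lemma 3.1.**

(a) *$\mathfrak L_K$ contains every vector of weight $\alpha$ in ${}^*\mathfrak u$ whose norm has exponent at most $\max_K\alpha$. If $K$ is a point, these vectors span $\mathfrak L_K$.*

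(b) *For $\pi\in\Pi$ we have $\pi U_K\pi^{-1}=U_{K+h(\pi)}$. Also ${}^*U\cap\Pi\subset U_K$.*

(c) *$U_K$ is a product of boundedly many of the groups $\exp(\mathcal O\xi_j(K))$.*

(d) *$W(K)$ is a continuous, positively homogeneous function of $b(K)$. The functions $W$ and $I$ are translation invariant, and $W$ vanishes on points.*

(e) *If $I(K,K')=W(K)$, then $b(K)\le b(K')$. If $b(K)\le b(K')$ and $W(K)=W(K')$, then $b(K)=b(K')$.*

*Proof.* The weight $\alpha$ part of $\mathfrak u$ is spanned by the brackets $e_J$ of generators with $\sum_{j\in J}\alpha_j=\alpha$. For these, $\sum_{j\in J}\max_K\alpha_j\ge\max_K\alpha$, with equality if $K$ is a point. This gives (a). Part (b) follows from (a), (1) and the remarks on $P\cap N$.

Part (c) follows by induction along the lower central series, replacing brackets by group commutators.

The determinant formula expresses $W(K)$ as a maximum of finitely many linear functions of $b(K)$. Conjugation by $\Pi$ preserves volume, and $h(\Pi)=V$. This gives (d).

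In (e), the hypotheses give $\mathfrak L_K\subset\mathfrak L_{K'}$ and $\mathfrak L_K=\mathfrak L_{K'}$ respectively. Project to $\mathfrak u/[\mathfrak u,\mathfrak u]$. ∎

In particular $W(\{0,z\})>0$ for $z\ne0$, so $W(K)$ is comparable to $\operatorname{diam}K$. Hence the linear maps that preserve $W$ form a compact group $\mathcal A$. Fix an $\mathcal A$-invariant inner product on $V$, and normalize $\ell_i=\langle z_i,\cdot\rangle$ with $|z_i|=1$.

By (e), removing arbitrarily small caps about a unit vector from the unit ball decreases $W$ exactly when that vector is some $z_i$. So $\mathcal A$ permutes the $z_i$ and is finite. Put
$$E=\{z:\ell_i(z)\le1\text{ for all }i\},\qquad\gamma_{ij}=1-\langle z_i,z_j\rangle,\qquad\gamma=\min_{i\ne j}\gamma_{ij}>0.$$
The polytope $E$ is compact by (2), and it is $\mathcal A$-invariant.

**Lemma 3.2.** *Let $K_0$ be a convex body and $\psi:K_0\to V$ a continuous map. Suppose $W(\psi K)=W(K)$ for all compact convex $K\subset\operatorname{int}K_0$. Then $\psi$ is affine with linear part in $\mathcal A$.*

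*Proof.* Taking $K$ to be a segment shows that $\psi$ is Lipschitz. Wherever $\psi$ is differentiable, its derivative lies in $\mathcal A$. So $\psi$ is $1$-Lipschitz.

For an interior point $z$ and small $t$, it follows that $\psi(\mathrm{Ball}(z,t))\subset\mathrm{Ball}(\psi z,t)$. By Lemma 3.1(e), these two sets have the same $b$. Thus $\varphi_i=\ell_i\psi$ satisfies $\varphi_i(y)=\varphi_i(z)+t$ for some $y$ with $|y-z|=t$.

The function $\varphi_i(y)-|\cdot-y|$ is smooth near $z$ and touches $\varphi_i$ from below at $z$. By (2), each $\varphi_i$ is then also touched from above by a smooth function. So $\psi$ is differentiable at every interior point. Its derivative takes finitely many values, so it is constant by Darboux's theorem. ∎

**Lemma 3.3.** *There are $\eta_0>0$ and $\mu_1,\dots,\mu_\nu>0$ with the following property. If $1\le b_i(K)\le1+\eta_0$ and $b_j(K)\le1-\gamma/4$ for all $j\ne i$, then*
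$$W(K)-I(E,K)=\mu_i\,(b_i(K)-1).$$

*Proof.* Call a bracket of generators *pure* if all their weights lie on the ray of $\ell_i$, and *mixed* otherwise. The mixed brackets span an ideal $\mathfrak i\neq\mathfrak u$. The weights of $\mathfrak u/\mathfrak i$ lie on the ray of $\ell_i$. Let $\mu_i\ell_i$ be their sum.

Write $\mathfrak L_K=\mathfrak L_K^{\rm pure}+\mathfrak L_K^{\rm mixed}$. For small $\eta_0$ we have $\mathfrak L_K^{\rm mixed}\subset\mathfrak L_E$. Also $\mathfrak L_K^{\rm pure}\subset\mathfrak L_{\{z\}}$, where $z=b_i(K)z_i$.

The ideal $\mathfrak i$ has a basis of mixed brackets $e_J$. For small $\eta_0$, each satisfies $\sum_{j\in J}\alpha_j(z)<\sum_{j\in J}\max_E\alpha_j$. So $\mathfrak L_{\{z\}}\cap{}^*\mathfrak i\subset\mathfrak L_E$. It follows that $\mathfrak L_K$ and $\mathfrak L_K\cap\mathfrak L_E$ have the same intersection with ${}^*\mathfrak i$.

The image of $\mathfrak L_K$ in ${}^*(\mathfrak u/\mathfrak i)$ has $\delta=\mu_ib_i(K)$. Since $\mathfrak L_E^{\rm pure}\subset\mathfrak L_K$, the image of $\mathfrak L_K\cap\mathfrak L_E$ equals that of $\mathfrak L_E$, which has $\delta=\mu_i$. Subtract. ∎

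### Boxes and flats

Let $Y$ be the group $U_\infty\Pi$. For $x=w\pi\in Y$ with $h(x)\in K$, the *$K$-box* of $x$ is
$$B(x,K)=\{y\in wU_K\Pi:h(y)\in K\}.$$
By Lemma 3.1(b), this is well defined, the $K$-boxes partition $h^{-1}(K)$, and left translations carry boxes to boxes. We write $K^\varepsilon$ for the closed $\varepsilon$-neighbourhood of $K$.

Choose $t_1,\dots,t_k\in P$ whose unscaled heights form a basis of $V$. For $z\in V$ with coordinates $\zeta_l$ in this basis, put
$$a(z)=t_1^{\lfloor R\zeta_1\rfloor}\cdots t_k^{\lfloor R\zeta_k\rfloor}\in\Pi\cap X.$$
Then $h(a(z))=z$. By the standard word length estimates in nilpotent groups, $a:V\to X$ is Hölder on bounded sets, with constants independent of $R$. We call the left translates of $a(V)$ *flats*.

**Lemma 3.4.** *A chain of subexponential length that starts at $x\in Y$ and has heights in $K$ ends in $B(x,K)$. In particular $X\subset Y$. The same conclusion holds for continuous paths in $X$. If $x\in X$ and $h(x)\in\operatorname{int}K$, then $B(x,K)$ contains a neighbourhood of $x$ in $X$.*

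*Proof.* Translate $x$ to $1$. In (3), $\varpi_m\in\Pi$, and the logarithms of the other factors form an internal subset of $\mathfrak L_K$. Their coordinates in a basis of $\mathfrak L_K$ therefore have a common subexponential bound. By the Baker–Campbell–Hausdorff formula, their product lies in $U_K$.

For a continuous path, approximate by broken geodesics and use $\bigcap_\varepsilon\mathfrak L_{K^\varepsilon}=\mathfrak L_K$. For the last assertion, use a short geodesic. ∎

**Lemma 3.5.** *If $0\in K$ and $u\in U_K$, then $d(1,u)\le C\operatorname{diam}K$. Hence $U_\infty\subset X$, and*
$$d(wua(z),wa(z))=0\quad\text{for }u\in U_{\{z\}}.\tag{4}$$
*If $K$ is convex and contains $0$, then each $u\in U_K$ is joined to $1$ by a continuous path in $U_Ka(K)$.*

*Proof.* Conjugating by powers of an element that contracts $\mathfrak n_{\alpha_j}$ gives $|\exp(te_j)|\le C\log(2+|t|)$. With Lemma 3.1(c), this proves the first claim. Equation (4) follows because $a(z)^{-1}ua(z)\in U_{\{0\}}$.

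For the last claim, write $u=g_1\cdots g_m$ as in Lemma 3.1(c). Each $g_l$ lies in $U_{\{y_l\}}$ for some $y_l\in K$. By (4), the flats through $g_1\cdots g_{l-1}$ and $g_1\cdots g_l$ are at distance zero at height $y_l$. ∎

The last lemma of this section does not involve ultrapowers.

**Lemma 3.6.** *Let $\xi_j$ be a nonzero multiple of $e_j$, and put $S_j=\{\exp(t\xi_j):|t|\le1\}$. Let $F\subset U$ be a bounded Borel set of positive volume with $\operatorname{vol}(FS_j)\le M\operatorname{vol}F$ for all $j$. Then*
$$\operatorname{vol}F\ge C^{-1}M^{-C}|\det(\xi_J)|$$
*for every basis $(\xi_J)$ of $\mathfrak u$ consisting of brackets of the $\xi_j$. Here $|\det|$ is the product over all places.*

*Proof.* At each place take the free nilpotent Lie algebra, of the same class as $\mathfrak u$, on symbols $\hat e_j$ for the generators at that place. Let $\mathfrak f$ be their sum, and let $\theta:\mathfrak f\to\mathfrak u$ send $\hat e_j$ to $\xi_j$. As in Lemma 3.1(c), fix $j_1,\dots,j_m$ such that the polynomial map $\Phi(t)=\log\prod_l\exp(t_l\hat e_{j_l})$ is onto $\mathfrak f$.

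Normalize $\operatorname{meas}\{|t|\le1\}=1$, and put $\tau=1/(2mM)$. For $F'\subset F$ and an index $j$, let
$$F''=\big\{x\in F':\operatorname{meas}\{|t|\le2:x\exp(t\xi_j)\in F'\}<\tau\big\}.$$
For every $y$, the set $\{|t|\le1:y\exp(t\xi_j)\in F''\}$ has measure at most $\tau$, and it is empty unless $y\in FS_j$. Integrating over $y$ gives $\operatorname{vol}F''\le\operatorname{vol}F/(2m)$.

Starting from $F$, delete such sets successively for $j=j_m,\dots,j_1$. Some point $x$ survives. Hence there is a set $\mathcal T\subset\{|t_l|\le2\}$ of measure at least $\tau^m$ with $x\exp\theta\Phi(\mathcal T)\subset F$.

Since $\Phi$ is onto, at each place some maximal minor of its Jacobian is a nonzero polynomial. The set where the product of the absolute values of these minors is below $s$ has measure at most $Cs^{1/C}$. Remove it from $\mathcal T$, with $s$ a small multiple of a large power of $\tau$. Then fix the variables not used in the minors by Fubini's theorem, and change variables, bounding the multiplicity by Bézout's theorem. This gives $\operatorname{meas}\Phi(\mathcal T)\ge C^{-1}M^{-C}$.

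The set $\Phi(\mathcal T)$ lies in a fixed compact set. So some slice of it parallel to the span of the $\hat e_J$ has measure at least $C^{-1}M^{-C}$. On that slice, $\theta$ multiplies measure by $|\det(\xi_J)|$. ∎

## 4. Complexity

Using a separated net, partition $G$ into countably many numbered Borel *cells*, each with a base point. The cells have bounded diameter and volume at least $C^{-1}$. Let $f=(f_n)$ be a sequence of $(L,L)$-quasi-isometries of $G$ with $f(1)\in X$. After a bounded perturbation, each $f_n$ is Borel. Then $f$ induces a bilipschitz homeomorphism of the cone.

Fix one oracle that records the following countable data:

* the action on cells of every $f_n$ and of a quasi-inverse;
* the numbers $\operatorname{vol}(Dp\cap D')$, for cells $D,D'$ and $p\in P$;
* the geometric lists of cells used below, each indexed by finitely many integers and cells and depending only on $G$.

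A *context* $c=(c_n)$ is any sequence of finite strings. A point of ${}^*G$ is treated as the sequence of its cell numbers. Let $\mathrm{Kol}(x|c)$ be the conditional Kolmogorov complexity of $x_n$ given $c_n$ and $n$, relative to the oracle, multiplied by $\log2$. Put
$$\kappa(x|c)=\lim_\omega\mathrm{Kol}(x|c)/R.$$
We use three standard facts [SUV, Chapters 1 and 2], all uniform in the condition.

* **(K1)** At most $2e^m$ strings have $\mathrm{Kol}(\cdot|c)\le m$, and they can be enumerated given $c$ and $m$.
* **(K2)** If $x$ belongs to a list that can be enumerated from $c$ and $o(R)$ further bits, then $\kappa(x|c)$ is at most the exponent of the length of the list.
* **(K3)** (Kolmogorov–Levin.) When the terms are finite, $\kappa(x|c)+\kappa(y|c,x)=\kappa(y|c)+\kappa(x|c,y)$.

Balls in $G$ grow at most exponentially, so $\kappa(\cdot|c)$ is Lipschitz on $X$. By the choice of oracle,
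$$\kappa(f(x)|c)=\kappa(x|c)\qquad(x\in X).$$

**Lemma 4.1.** *Let $x\in Y$ with $h(x)\in K$.*

(a) *For every $c$ there is $u\in U_{K-h(x)}$ with $\kappa(xu|c)\ge W(K)$. Note that $xu\in B(x,K)$.*

(b) *If $y\in B(x,K)\cap B(x',K')$, then $\kappa(y|x,x')\le I(K,K')$. In particular $\kappa(y|x)\le W(K)$ for all $y\in B(x,K)$.*

(c) *If $x'\in B(x,K)$ and $y\in B(x',K')$, then $\kappa(y|x)\le W(K)+W(K')-I(K,K')$.*

*Proof.* A cell meets a coset of $U$ in a set of bounded $U$-volume. So (a) follows from (K1).

For (b) and (c), replace $x$ and $x'$ by the base points of their cells. This does not change the boxes. For counting purposes we may translate $x$ to $1$. Write $y=u\pi$ with $\pi\in\Pi$ and $u\in H$, where $H=U_K$ in (b) and $H=U_KU_{K'}$ in (c).

By the definition of $\Pi$, the cell of $\pi$ can be specified by $o(R)$ bits. Let $\bar\pi$ be its base point. The element $u$ lies in an internal set $Q\subset H$ specified by $O(\log R)$ bits. Indeed, we can take a cube $\exp\{\sum t_Je_J:|t_J|\le e^{k_J}\}$ with integers $k_J=O(R)$, or a product of two cubes.

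So $y$ belongs to the list of cells within bounded distance of $Q\bar\pi$. Let $\Omega$ be a compact identity neighbourhood in $U$. By packing, the list has length at most $C\operatorname{vol}(Q\bar\pi\Omega\bar\pi^{-1})$. Since $\bar\pi\Omega\bar\pi^{-1}\subset U_{\{h(y)\}}$, this last set is an internal subset of $U_K$ in (b). In (c), it is a product $Q_1Q_2$ of internal subsets of $U_K$ and $U_{K'}$.

In (b), intersect the list with the corresponding list for $x'$. This replaces $Q$ by an internal subset of a single coset of $U_K\cap U_{K'}$. So the exponent is at most $I(K,K')$.

In (c), let $Q_0\subset U_K\cap U_{K'}$ be internal. The convolution $1_{Q_1Q_0}*1_{Q_0^{-1}Q_2}$ is at least $\operatorname{vol}Q_0$ on $Q_1Q_2$. Integrating gives the bound. ∎

A point $x$ is *maximal in* a set $B\ni x$, for the context $c$, if $\kappa(y|c)\le\kappa(x|c)$ for all $y\in B$.

**Lemma 4.2.** *Let $B$ be a $K$-box and $c$ a context.*

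(a) *For every separable $Z\subset B\cap X$ there is $q\in B$ such that the context $c'=(c,q)$ has these properties:*

* *$\kappa(\cdot|c')\le W(K)$ on $B$;*
* *a point $y\in Z$ is maximal in $B$ for $c$ if and only if $\kappa(y|c')=W(K)$;*
* *a point of $Z$ that is maximal for $c$ in a subset of $B$ remains so for $c'$.*

(b) *If $\kappa(\cdot|c)\le W(K)$ on $B$, then for every $y\in Y$ there is $q\in B$ with $\kappa(y|c,q)=\kappa(y|c)$.*

We call the passage from $c$ to $c'$ in (a) *naming $B$ over $Z$*.

*Proof.* (a) Choose $y^1,y^2,\ldots\in B$ that include a dense subset of $Z$ and a maximizing sequence for $\kappa(\cdot|c)$. Let $\hat y$ be the context whose $n$th string lists $y^1_n,\dots,y^n_n$. Choose $q\in B$ with $\kappa(q|c,\hat y)\ge W(K)$.

Then $\kappa(q|c,y)\le W(K)$ for all $y\in B$, with equality at each $y^l$. By (K3),
$$\kappa(y|c')\le\kappa(y|c)+W(K)-\kappa(q|c)\qquad(y\in B).$$
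Equality holds at each $y^l$, and hence on $Z$. Lemma 4.1(b) gives $\kappa(\cdot|c')\le W(K)$ on $B$. Applying this to the $y^l$ shows that $q$ is maximal in $B$ for $c$. The assertions follow.

(b) Choose $q\in B$ with $\kappa(q|c,y)\ge W(K)\ge\kappa(q|c)$, and apply (K3). ∎

**Lemma 4.3.** *For $x\in X$ and a context $c$, there is $x'$ in the cell of $x$ such that $\kappa(x'a(z)|c)\ge\kappa(x|c)$ for all $z\in V$.*

*Proof.* Put $s=\lceil\sqrt R\rceil$ and $m=\lfloor\mathrm{Kol}(x|c)\rfloor-2s$. Let $Z$ be the union of the cells of complexity at most $m$. For $p\in P$ with $|p|_P\le R^2$, call a cell $D$ *$p$-bad* if $\operatorname{vol}(Dp\cap Z)>e^{-s}$.

By unimodularity, there are at most $Ce^{m+s}$ $p$-bad cells. They can be enumerated from $c$ and $O(\log R)$ bits. So their complexity is at most $m+s+O(\log R)$, and the cell of $x$ is not among them.

There are only polynomially many such $p$. Hence some $x'$ in the cell of $x$ satisfies $x'p\notin Z$ for all of them. ∎

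**Lemma 4.4.** *If $x\in X$ is maximal in $B(x,K_1)$ and in $B(x,K_2)$, then it is maximal in $B(x,K_1\cup K_2)$.*

*Proof.* Put $K=K_1\cup K_2$. After naming $B(x,K)$ over $\{x\}$, it suffices to show that the hypothesis implies $\kappa(x|c)\ge W(K)$.

Define $S_j$ as in Lemma 3.6, with $\xi_j=\xi_j(K-h(x))$, taking the scalars to be integral powers of a prime. Each $S_j$ lies in $U_{K_1-h(x)}$ or in $U_{K_2-h(x)}$. Let $D$ be the cell of $x$. Let $m$ be the largest complexity of a cell meeting $\bigcup_jDS_j$, rounded up. By hypothesis, $m=\mathrm{Kol}(x|c)+o(R)$.

Let $Z$ be the union of the cells of complexity at most $m$. Let $F\subset Z$ be the union of the cells $D'$ with $D'S_j\subset Z$ for all $j$. The cells of $F$ include $D$, and they can be enumerated from $c$ and $O(\log R)$ bits. So $\operatorname{vol}F\ge e^{m-o(R)}$, whereas $\operatorname{vol}Z\le Ce^m$.

Integrating over $G/U$, we find $g$ such that $F_g=g^{-1}F\cap U$ has positive volume and
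$$\operatorname{vol}(F_gS_j)\le\operatorname{vol}(g^{-1}Z\cap U)\le e^{o(R)}\operatorname{vol}F_g\quad\text{for all }j.$$
Lemma 3.6 gives $\operatorname{vol}F_g\ge e^{RW(K)-o(R)}$. So $Z$ contains at least $e^{RW(K)-o(R)}$ cells, and $m\ge RW(K)-o(R)$. ∎

## 5. Paths of local maxima

**Proposition 5.1.** *Let $Z\subset X$ be the image of a path all of whose points are local maxima of $\kappa(\cdot|c)$. Put $K=h(Z)$.*

(a) *For all small $\varepsilon>0$, every point of $Z$ is maximal in its $K^\varepsilon$-box.*

(b) *$W(hf(Z))=W(K)$.*

*Proof.* (a) A continuous function on an interval that has a local maximum at every point takes only countably many values, so it is constant. Thus $\kappa(\cdot|c)$ has a constant value $\kappa_0$ on $Z$. By compactness, it is at most $\kappa_0$ on a uniform neighbourhood of $Z$.

Let $x\in Z$ and $y\in B(x,\mathrm{Ball}(h(x),2\varepsilon))$. Write $y=xu\pi$ with $u\in U_{\mathrm{Ball}(0,2\varepsilon)}$ and $|h(\pi)|\le2\varepsilon$. For small $\varepsilon$, the point $y'=xua(h(\pi))$ lies in the neighbourhood above, by Lemma 3.5. Since $y\in B(y',\{h(y')\})$, we have $\kappa(y|y')=0$. Hence $\kappa(y|c)\le\kappa_0$. So $x$ is maximal in its $\mathrm{Ball}(h(x),2\varepsilon)$-box.

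Choose points $x_0,\dots,x_m$ along the path so that the height varies by less than $\varepsilon$ on each intervening arc. Put $K_l=\bigcup_{l'\le l}\mathrm{Ball}(h(x_{l'}),2\varepsilon)$.

Suppose $x_l$ is maximal in its $K_l$-box. Then so is $x_{l+1}$, since it lies in that box and has the same complexity. By Lemma 4.4, $x_{l+1}$ is maximal in its $K_{l+1}$-box. Since $K_m\supset K^\varepsilon$, induction proves (a).

(b) Name the $K^\varepsilon$-box containing $Z$ over $Z$. In the new context, $Z$ consists of local maxima with value $W(K^\varepsilon)$. Therefore so does $f(Z)$. By (a), the points of $f(Z)$ are maximal in their $hf(Z)$-box. Lemma 4.1(a) now gives $W(hf(Z))\le W(K^\varepsilon)$.

Let $\varepsilon\to0$. The reverse inequality follows by applying the same argument to $f^{-1}$ and $f(Z)$. ∎

**Proposition 5.2.** *Let $K$ be a convex body and $B$ a $K$-box. Let $y:K\to B\cap X$ be continuous, with $h(y(z))=z$ and with every $y(z)$ maximal in $B$. Then $\psi=hfy$ is affine with linear part in $\mathcal A$, and every $fy(z)$ is maximal in its $\psi K$-box.*

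*Proof.* Let $K'\subset\operatorname{int}K$ be compact and convex. It is the image of a path, and $y(K')$ consists of local maxima. By Proposition 5.1, $W(\psi K')=W(K')$, and the points of $fy(K')$ are maximal in their $\psi K'$-box. Lemma 3.2 gives the first assertion.

Name the $\psi K$-box containing $fy(K)$ over $fy(K)$. The points of $fy(K')$ remain maximal in their $\psi K'$-box, so their new complexity is at least $W(K')$. Let $K'$ increase to $K$. By continuity, the new complexity equals $W(K)$ on all of $fy(K)$. Now apply Lemma 4.2(a). ∎

**Corollary 5.3.** *Let $K$ be a convex body. If $x\in X$ is maximal in its $K$-box, then $f(x)$ is maximal in its $\big(hf(x)+A(K-h(x))\big)$-box for some $A\in\mathcal A$.*

*Proof.* Take $y(z)=x'a(z-h(x))$, with $x'$ from Lemma 4.3. ∎

## 6. Crossing a face

Let $\mathcal C\subset U_\infty$ be a left coset of a conjugate of $U_K$. An internal subset of $\mathcal C$ is *large* if its volume has exponent $W(K)$. A statement holds for *almost every* $w\in\mathcal C$ if the exceptions are covered by countably many internal sets, none of which contains a large subset of $\mathcal C$.

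This notion is closed under countable conjunctions. By saturation, every large set contains a point that is not exceptional.

For $w\in U_\infty$, put $\psi_w(z)=hf(wa(z))$.

**Proposition 6.1.** *There is $\eta>0$, depending only on $G$ and $L$, with the following property. Put $E^+=E\cup\bigcup_i\mathrm{Ball}(z_i,\eta)$. For all $\rho>0$ and $w_0\in U_\infty$, and almost every $w\in w_0U_{\rho E}$, the map $\psi_w$ is affine on $\rho E^+$ with linear part in $\mathcal A$.*

*Proof.* Replacing $R$ by $\rho R$, we may assume $\rho=1$. Put $\eta'=\min(\eta_0,\gamma/10)$. The maps $\psi_w$ are equicontinuous. Choose $\eta\le\eta'$ so that every $\psi_w$ maps $\mathrm{Ball}(z_i,\eta)$ into $\mathrm{Ball}(\psi_w(z_i),\eta')$ for every $i$.

Use the context $c=w_0$. Then $\kappa(\cdot|c)\le W(E)$ on $B=B(w_0,E)$.

If $wa(z)$ and $w'a(z)$ share a cell, with $w,w'\in w_0U_E$, then $w^{-1}w'\in U_E\cap U_{\{z\}}$. So for a large set $Q$, the number of cells meeting $Qa(z)$ has exponent at least $W(E)-I(E,\{z\})$. By (K1), almost every $w$ satisfies
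$$\kappa(wa(z)|c)\ge W(E)-I(E,\{z\})\tag{5}$$
for a countable dense set of $z$, and hence for all $z$. Fix such a $w$.

For $z\in E$, the right side of (5) is $W(E)$. So the points of $wa(E)$ are maximal in $B$. By Proposition 5.2, $\psi_w$ agrees on $E$ with an affine map $\psi$, with linear part $A\in\mathcal A$. Define a permutation $\sigma$ by $Az_j=z_{\sigma j}$, and put $\Delta=\psi_w-\psi$.

Fix $i$ and $z'\in\mathrm{Ball}(z_i,\eta)$ with $\ell_i(z')>1$. We must show that $\Delta(z')=0$. Put
$$x=wa(z_i),\qquad x'=wa(z'),\qquad\Sigma=\psi_w([z_i,z']).$$
By Lemma 3.4, $f(x)$ and $f(x')$ lie in the same $\Sigma$-box. By (5) and Lemma 3.3,
$$\kappa(x'|c)\ge W(E)+\mu_i(\ell_i(z')-1).\tag{6}$$

**Step 1: $\ell_{\sigma j}(\Delta(z'))\ge0$ for all $j\ne i$.**

Put $F=z'+\frac12(E-z_i)$ and $K=E\cap F$. Then $z_i\in K$ and $b_i(F)=\ell_i(z')$. For $j\ne i$, the point $z'+\frac12(z_j-z_i)$ lies in $K$, so
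$$b_j(K)=b_j(F)=\ell_j(z')+\tfrac12\gamma_{ij}\le1-\gamma/4.$$
By Lemmas 4.1(c) and 3.3, the right side of (6) bounds $\kappa(\cdot|c)$ on $B(x,F)$. Hence $x'$ is maximal in $B(x,F)$.

Name this box over $wa(F)$, obtaining a context $c'$. For $c'$, the point $x'$ is maximal in it with complexity $W(F)$. The points of $wa(K)$ remain maximal in their $K$-box. This has two consequences.

* By Proposition 5.2, $f(x)$ is maximal for $c'$ in $B_1=B(f(x),\psi K)$.
* By Corollary 5.3, $\kappa(\cdot|c')\le W(F')$ on $B_2=B(f(x'),F')$, where $F'=\psi_w(z')+\frac12(E-z_l)$ for some index $l$.

By Lemma 4.2(b), choose $q_2\in B_2$ with $\kappa(f(x)|c',q_2)=\kappa(f(x)|c')$. Then $f(x)$ is still maximal in $B_1$ for $(c',q_2)$. Naming $B_1$ over $\{f(x)\}$ gives $q_1\in B_1$ with $\kappa(f(x)|c',q_2,q_1)=W(\psi K)$.

On the other hand, $f(x)\in B(q_1,\psi K)\cap B(q_2,F'\cup\Sigma)$. Lemmas 4.1(b) and 3.1(e) therefore give
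$$b(\psi K)\le b(F'\cup\Sigma).$$

For $j\ne i$ we have $b_{\sigma j}(\psi K)=\ell_{\sigma j}(\psi z')+\frac12\gamma_{ij}$. This exceeds $b_{\sigma j}(\Sigma)$, because $\Sigma$ lies within $2\eta'$ of $\psi z'$. So it is at most $b_{\sigma j}(F')$, which means that
$$\ell_{\sigma j}(\Delta(z'))\ge\tfrac12(\gamma_{\sigma i,\sigma j}-\gamma_{l,\sigma j})\qquad(j\ne i).$$
If $l\ne\sigma i$, taking $\sigma j=l$ gives $|\Delta(z')|\ge\gamma/2>2\eta'$, which is false. Thus $l=\sigma i$, and Step 1 follows.

By (2), we conclude that $\ell_{\sigma i}(\Delta(z'))\le0$, with equality only if $\Delta(z')=0$. The same holds at every point of $[z_i,z']$.

**Step 2: equality holds.**

By Proposition 5.2, $\kappa(\cdot|c)\le W(E)$ on $B(f(x),\psi E)$. Choose $q$ in this box with $\kappa(f(x')|c,q)=\kappa(x'|c)$. The polytope $\psi E$ is a translate of $E$. Lemma 4.1(c) and the translated form of Lemma 3.3 give
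$$\kappa(x'|c)\le W(E)+\mu_{\sigma i}\big(b_{\sigma i}(\Sigma)-\ell_{\sigma i}(\psi z_i)\big).$$
Combining this with (6) and Step 1,
$$\mu_i(\ell_i(z')-1)\le\mu_{\sigma i}\max_{z\in[z_i,z']}\big(\ell_i(z)-1+\ell_{\sigma i}(\Delta(z))\big)\le\mu_{\sigma i}(\ell_i(z')-1).$$

So $\mu_i\le\mu_{\sigma i}$ for every $i$. Since $\sigma$ is a permutation, $\mu_i=\mu_{\sigma i}$, and both inequalities above are equalities. The maximum can then be attained only at $z=z'$, with $\ell_{\sigma i}(\Delta(z'))=0$. Hence $\Delta(z')=0$. ∎

## 7. Proof of the height theorem

Let $Q,Q'\subset U$ be compact sets of positive volume. Averaging over $g$ shows that
$$\operatorname{vol}(Qg\cap Q')\ge\frac{\operatorname{vol}Q\,\operatorname{vol}Q'}{\operatorname{vol}(Q^{-1}Q')}\quad\text{for some }g\in Q^{-1}Q'.\tag{7}$$
The analogous statement holds for left translates.

In particular, let $H\supset U_K$ be a conjugate of some $U_{K'}$. Then every large subset of a left coset of $H$ contains a large subset of some left coset of $U_K$.

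The set of $w$ for which $\psi_w$ is not affine on $\rho E^+$ is a countable union of internal sets. Indeed, failure is witnessed by an open condition on the values at finitely many rational points. Proposition 6.1 therefore implies:

$(*)$ *If $H\supset U_{\rho E}$ is a conjugate of some $U_{K'}$, then $\psi_w$ is affine on $\rho E^+$ for almost every $w$ in each left coset of $H$.*

**Proposition 7.1.** *For every $x\in{}^*G$ there is $A_x\in\mathcal A$ such that*
$$h\big(f(x)^{-1}f(xwa(z))\big)=A_xz\qquad\text{for all }w\in U_\infty,\ z\in V.$$

*Proof.* Replacing $f$ by $g\mapsto f(x)^{-1}f(xg)$, assume $x=1=f(1)$.

Given $\rho>0$, put $\rho_0=\rho/(1+\eta/2)$. There is $\tau>0$, independent of $\rho$, such that every $\rho'\in[\rho,(1+\tau)\rho]$ satisfies
$$\rho'<(1+\eta)\rho_0\qquad\text{and}\qquad gU_{\rho_0E}\,g^{-1}\subset U_{\rho E}\ \text{ for all }g\in U_{\rho'E}.$$
To see the inclusion, consider a bracket with one entry $\xi_j(\rho_0E)$ and boundedly many entries $\xi_{j'}(\rho'E)$. For small $\tau$, the loss in the first entry outweighs the gain in the others, so the bracket lies in $\mathfrak L_{\rho E}$.

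Fix $w_0\in U_\infty$, and put $\mathcal C=w_0U_{\rho E}$ and $\mathcal C'=w_0U_{\rho'E}$. For $g\in U_{\rho'E}$, the set $\mathcal Cg$ is a left coset of $g^{-1}U_{\rho E}\,g\supset U_{\rho_0E}$. By $(*)$, $\psi_{wg}$ is affine on $\rho_0E^+$ for almost every $w\in\mathcal C$.

Write $g=g_1\cdots g_m$ as in Lemma 3.1(c), and apply this to each partial product. For each $l$ there is $i$ such that $g_l\in U_{\{z\}}$ whenever $\ell_i(z)\ge\rho'$. By (4), $\psi_{wg_1\cdots g_{l-1}}$ and $\psi_{wg_1\cdots g_l}$ agree on that half-space. The half-space meets $\rho_0E^+$ in a set with nonempty interior. Therefore, for each $g\in U_{\rho'E}$,
$$\psi_{wg}=\psi_w\text{ on }\rho_0E\quad\text{for almost every }w\in\mathcal C.\tag{8}$$

Let $\varphi(w)$ be the tuple of values of $\psi_w$ on a fixed affine basis in $\rho_0E$. Call a tuple *essential* for $\mathcal C$ if the $\varphi$-preimage of each of its neighbourhoods contains a large subset of $\mathcal C$. By second countability, $\varphi(w)$ is essential for almost every $w\in\mathcal C$. The same applies to $\mathcal C'$.

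Suppose $\mathcal C$ and $\mathcal C'$ have essential values that differ. Choose large sets $Q\subset\mathcal C$ and $Q'\subset\mathcal C'$ with disjoint $\varphi$-images. By (7), there is $g\in U_{\rho'E}$ such that $Q\cap Q'g^{-1}$ is large in $\mathcal C$. This contradicts (8).

So there is a single affine map $\Psi_{w_0,\rho}$, with linear part in $\mathcal A$, that equals $\psi_w$ on $\rho E$ for almost every $w\in w_0U_{\rho E}$. Moreover $\Psi_{w_0,\rho}=\Psi_{w_0,\rho'}$. This map is therefore independent of $\rho$. Taking $\rho$ large shows that it is also independent of $w_0$. Call it $\Psi$.

Now let $\rho\to0$. The coset $w_0U_{\rho E}$ shrinks to $w_0$ by Lemma 3.5, so $hf(w_0)=\Psi(0)$. Thus $hf$ is constant on all of $U_\infty$.

Apply this conclusion to $g\mapsto f(a(z)g)$. Since $a(z)$ normalizes $U_\infty$, it shows that $\psi_w(z)$ does not depend on $w$. Hence $\psi_w=\Psi$ for every $w$, and $\Psi(0)=0$. ∎

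It remains to handle the directions of polynomial growth.

**Proposition 7.2.** *Let $x_0,\dots,x_m$ be a chain of subexponential length. Suppose that it and its image under $f$ have unscaled height variation $O(R)$. Then*
$$A_{x_m}=A_{x_0}\qquad\text{and}\qquad h\big(f(x_0)^{-1}f(x_m)\big)=A_{x_0}h(x_0^{-1}x_m).$$

*Proof.* Assume $x_0=1=f(1)$, and put $y=x_m$. By Lemma 3.4, all $x_k$ and $f(x_k)$ lie in $Y$. We must show that the affine maps
$$\Psi(z)=A_1z,\qquad\Psi'(z)=hf(y)+A_y(z-h(y))$$
coincide.

Let $K$ be any compact convex set that contains every $h(x_k)$ and is such that $\Psi'K$ contains every $hf(x_k)$. Choose $w\in U_K$ with $\kappa(w)\ge W(K)$, in the empty context. By Lemma 3.5 and Proposition 7.1, $f(w)$ is joined to $1$ by a path with heights in $\Psi K$.

There is a second route from $1$ to $w$, in three parts.

1. Follow the chain from $1$ to $y$.
2. Go from $y$ to $wy$ within $y\,U_{K-h(y)}\,a(K-h(y))$. This is possible by Lemma 3.5, because $y\in B(1,K)$ implies $y^{-1}wy\in U_{K-h(y)}$.
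3. Follow the chain $(wx_k)$ backwards from $wy$ to $w$.

By Proposition 7.1 at $y$, the image of the second part has heights in $\Psi'K$. Since $x_k^{-1}wx_k\in U_\infty$, Proposition 7.1 at $x_k$ gives $hf(wx_k)=hf(x_k)$. So the image of the whole route has heights in $\Psi'K$.

Thus $f(w)\in B(1,\Psi K)\cap B(1,\Psi'K)$, and
$$W(K)\le\kappa(f(w))\le I(\Psi K,\Psi'K).$$
Lemma 3.1(e) gives $b(\Psi K)=b(\Psi'K)$.

Replace $K$ by the convex hull of $K$ and an arbitrary point $z$. We obtain $\ell_i\Psi(z)=\ell_i\Psi'(z)$ whenever the left side is large. Hence $\Psi=\Psi'$. ∎

From now on, $h$ and $d$ are unscaled again.

**Proof of Theorem C.** Let $f$ be an $(L,L)$-quasi-isometry, $x\in G$, and $R\geq1$ an integer. Let $A(f,x,R)$ be an element of $\mathcal A$ closest to the linear map
$$h(t_l)\mapsto R^{-1}\big(hf(xt_l^R)-hf(x)\big).$$
Consider arbitrary sequences $f_n$, $x_n$, $x_n'$ and $R_n\to\infty$, with $d(x_n,x_n')\le1$. By Propositions 7.1 and 7.2, for $\omega$-almost every $n$,
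$$A(f_n,x_n,R_n)=A(f_n,x_n,R_n+1)=A(f_n,x_n',R_n)=A_x.$$
Hence there is $R_0(L)$ such that $A(f,x,R)$ is independent of $x$ and of $R\ge R_0(L)$. Call this element $A_f$.

Suppose the estimate fails for some $L$ and $\varepsilon$. Then there are maps $f_n$, and chains of length $m_n$ and height variation $H_n$, whose errors satisfy
$$\mathrm{err}_n>\varepsilon H_n+n\log(m_n+2).$$
Let $H_n'$ be the height variation of the image of the chain, and put $R_n=\lceil\max(H_n,H_n')\rceil$. Since $\mathrm{err}_n\le2R_n$, we have $R_n\to\infty$ and $m_n$ is subexponential.

Proposition 7.2 applies to every initial segment of the chain. So the error is $o(R_n)$ uniformly along the chain, in the $\omega$-limit. Since $A_{f_n}$ is an isometry, $H_n'=H_n+o(R_n)$, and hence $H_n=R_n-o(R_n)$. This contradicts $\mathrm{err}_n>\varepsilon H_n$. ∎

## 8. Proof of Theorem A and Corollary B

Let $\Lambda$ be quasi-isometric to $\Gamma$. Then $\Lambda$ is amenable. By Proposition 2.1, there is a quasi-isometry $\phi:\Lambda\to G$ to a model, with $\phi(1)=1$. Constants may now depend on $\phi$.

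Conjugating left translations by $\phi$ gives quasi-isometries $f_\lambda$ of $G$ with uniform constants. By Theorem C, $A_f$ is the unique linear map with $hf(y)-hf(1)=A_fh(y)+o(|y|)$. So $\lambda\mapsto A_{f_\lambda}$ is a homomorphism to $\mathcal A$. Let $\Lambda_1$ be its kernel, which has finite index.

Put $u=h\phi$. Using a right-invariant mean on $\Lambda_1$, define
$$\chi(g)=\operatorname*{mean}_{\lambda\in\Lambda_1}\big(u(\lambda g)-u(\lambda)\big).$$
This is a homomorphism $\Lambda_1\to V$.

Suppose $g\in\Lambda_1$ is joined to $1$ by a path of length $m$ in the Cayley graph of $\Lambda$, along which $|u|\le H$. Apply Theorem C, with $\varepsilon=1/2$, to each $f_\lambda$ with $\lambda\in\Lambda_1$, and average. This gives
$$|\chi(g)-u(g)|\le\tfrac12H+C\log(m+2).\tag{9}$$

Let $S\subset\ker\chi$ be a finite symmetric set containing $1$, and put $H_m=\max_{S^m}|u|$. Each element of $S^m$ is reached by a path of length $O_S(m)$ along which $|u|\le H_m+O_S(1)$. By (9),
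$$H_m\le\tfrac12H_m+C\log m+O_S(1).$$
So $H_m\le2C\log m+O_S(1)$. Lemma 2.2 now gives $|S^m|=O_S(m^{C'})$, where $C'$ does not depend on $S$.

By Gromov's theorem [Gr], $\langle S\rangle$ is virtually nilpotent. Its Hirsch length is at most its degree of growth, hence at most $C'$. The image of $\chi$ is finitely generated abelian. Therefore $\Lambda$ is elementary amenable of finite Hirsch length.

By Hillman–Linnell [HL] and Wehrfritz [We], the quotient of such a group by its largest locally finite normal subgroup $T$ is virtually a torsion-free solvable group of finite rank.

For elementary amenable groups of finite Hirsch length, the Hirsch length equals the rational homological dimension [KM]. By Sauer [Sa], two quasi-isometric groups of finite rational homological dimension have the same dimension. This proves Theorem A. ∎

**Proof of Corollary B.** A finite-by-(virtually solvable) group is virtually solvable, as one sees by passing to the centralizer of the finite subgroup. This gives part 1.

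For part 2, we use two theorems of Kropholler [Kr]. Solvable groups of type $FP_\infty$ are virtually torsion-free of finite rank. Elementary amenable groups of type $FP_\infty$ have a bound on the orders of their finite subgroups. So Theorem A applies. Since type $FP_\infty$ is a quasi-isometry invariant [Al], the subgroup $T$ is finite.

For part 3, part 2 shows that $\Lambda$ has a finite index subgroup that is torsion-free, solvable and of type $FP$. Among groups of type $FP$, Poincaré duality is a quasi-isometry invariant [Ge]. The solvable Poincaré duality groups are exactly the torsion-free polycyclic groups [Bi]. ∎
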